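\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\guide}[1]{\smallskip\noindent\textbf{\underline{Section~\ref{#1}}}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\p}{\partial}
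\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\les}{\lesssim}
\newcommand{\td}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Wave maps with bounded critical norm]{Wave maps with bounded critical norm in $d+1$ dimensions, $d\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps from $\R^{d+1}$, $d\ge4$, into an arbitrary compact Riemannian manifold, with no symmetry or smallness hypothesis. We prove that a bound on the critical Sobolev norm implies a global Strichartz bound. Thus a smooth solution can blow up, or fail to scatter, only if its critical norm is unbounded, and weak solutions with bounded critical norm are unique.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns large wave maps from $\R^{d+1}$, $d\ge4$, into a compact Riemannian manifold $M$ without boundary. Such maps can form singularities. Our main result is that no singularity forms, and the solution scatters, provided that the scale invariant Sobolev norm remains bounded.

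We embed $M$ isometrically in $\R^N$ and denote its second fundamental form by $\mathcal S$. With $\Box=-\p_t^2+\Delta$, the equation is
\begin{equation}\label{wm}
\Box\phi=\mathcal S(\phi)(\p^\alpha\phi,\p_\alpha\phi).
\end{equation}
We write $\p=\nabla_{t,x}$ and $\nabla=\nabla_x$. The energy $\frac12\int|\p\phi|^2dx$ is conserved. For $d\ge3$ it is supercritical for the scaling $\phi\mapsto\phi(\la t,\la x)$, which instead preserves the norm of $\p\phi(t)$ in
\[
\cH=\dot H^{\frac d2-1}(\R^d)\subset L^d(\R^d).
\]

\begin{defn}
A \emph{wave map} on an interval $I$ is a distributional solution $\phi:I\times\R^d\to M$ of \eqref{wm} with $\p\phi\in L^\infty_{loc}(I;\cH)$.
\end{defn}

The small data theory at this regularity begins with Tao \cite{Tao1}, who treated spheres. More general targets in high dimensions were handled by Klainerman--Rodnianski \cite{KR}, Shatah--Struwe \cite{SS} and Nahmod--Stefanov--Uhlenbeck \cite{NSU}. We use the following part of Tataru's theorem.

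\begin{thm}[\cite{Tat}]\label{t:small}
If $(\phi(0),\p_t\phi(0)):\R^d\to TM$ and $\|\p\phi(0)\|_\cH$ is sufficiently small, then there is a global wave map with these data, and $\sup_t\|\p\phi(t)\|_\cH\les\|\p\phi(0)\|_\cH$.
\end{thm}

For large data there is self-similar blow-up, for spheres \cite{Sha} and for some negatively curved targets \cite{CST}; see \cite{DM} for its stability without symmetry. When $d\ge7$ there is also blow-up by concentration of a harmonic map \cite{GIN}. The profiles in these examples have infinite critical norm. The \emph{critical norm problem} asks whether that norm must always become unbounded when regularity or scattering fails.

For the Navier--Stokes equations such a criterion is due to Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. For supercritical wave equations with power nonlinearities see, among others, \cite{KM2,KV,Bul,DKM}. For wave maps the closest result we know is that of Dodson and Lawrie \cite{DL}. They settled the problem for corotational maps from $\R^{3+1}$ into $\mathbb S^3$ or $\mathbb H^3$, where \eqref{wm} becomes a radial scalar equation with no derivatives in the nonlinearity. Without symmetry there are two further obstacles. The nonlinearity is not perturbative at critical regularity, and the virial identity has no sign.

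We measure dispersion by the endpoint Strichartz norm
\[
\|\phi\|_{S(I)}=\|\p\phi\|_{L^2(I;\dot B^{d/p-1/2}_{p,2})},\qquad p=\frac{2(d-1)}{d-3},
\]
which controls $\|\p\phi\|_{L^2L^{2d}}$.

\begin{thm}[Critical Norm Theorem]\label{t:main}
Let $d\ge4$ and let $M$ be compact. There is a function $F:(0,\infty)\to(0,\infty)$ such that every wave map on any interval $I$ with
\begin{equation}\label{Lam}
\sup_{t\in I}\|\p\phi(t)\|_\cH\le\Lambda
\end{equation}
satisfies $\|\phi\|_{S(I)}\le F(\Lambda)$.
\end{thm}

\begin{cor}\label{c:main}
Let $d\ge4$ and let $M$ be compact.
\begin{enumerate}
\item (Blow-up Criterion) If the solution with smooth data, constant outside a compact set, has a finite maximal time $T_+$ of smooth existence, then $\limsup_{t\to T_+}\|\p\phi(t)\|_\cH=\infty$.
\item (Scattering) If \eqref{Lam} holds on $[0,\infty)$, there are a gauge $U(t,x)\in O(N)$ and a free wave $u$ with $\|U\p\phi(t)-\p u(t)\|_\cH\to0$ as $t\to\infty$.
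\item (Uniqueness) Two wave maps with the same data coincide.
\end{enumerate}
\end{cor}

\begin{rem}
Masmoudi and Planchon \cite{MP} proved uniqueness for $\p\phi\in C(I;\cH)$. Continuity in time makes the solution locally small. Part (3) assumes only boundedness, which a priori allows concentration.
\end{rem}

\begin{rem}
The proof uses compactness and gives no formula for $F$. It does not cover $d=3$, since it needs the endpoint Strichartz estimate and the integrability of the decay rate $t^{-(d-1)/2}$.
\end{rem}

Our starting point is the work of Sterbenz and Tataru \cite{ST} in $2+1$ dimensions. They showed that a large wave map obeys a space-time bound if it is \emph{energy dispersed}, meaning that its Littlewood--Paley pieces are uniformly small. We use this principle and two of their devices. One is the diffusion gauge, an exactly orthogonal renormalization defined by an ODE in the frequency parameter. The other is the use of antisymmetry and a large frequency gap to almost conserve the energy at each frequency. They remark that their theorem has a higher dimensional analogue, and Proposition~\ref{p:disp} is a version of it for weak solutions satisfying \eqref{Lam}. Most of our work goes into removing the dispersion hypothesis. In two dimensions concentration is analyzed in \cite{ST2} by monotonicity formulas at the critical scaling, which are not available here.

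The division into compactness and rigidity follows Kenig and Merle \cite{KM}. However, we need neither a minimal counterexample nor a profile decomposition such as that of \cite{KS}. Other debts are recorded below.

\subsection{A guide to the paper}
The paper has two layers. The first consists of Sections~\ref{s:std}--\ref{s:main} and proves the theorem from a short list of statements.

\guide{s:std} fixes notation and states the standard tools.

\guide{s:new} states the new results: a large data gauge, the dispersed estimate, a functional measuring radiation, and a rigidity theorem.

\guide{s:main} proves the main theorem. A large $S$ norm forces many points of concentration, and only boundedly many of them can radiate. This produces a solution forbidden by the rigidity theorem.

\smallskip
The second layer supplies the proofs.

\guide{s:tools} treats the standard tools.

\guide{s:gauge} constructs the gauge. We solve the ODE of \cite{ST} and recover the connection from its curvature, as in Tao's caloric gauge \cite{Tao2}.

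\guide{s:disp} proves the dispersed estimate. A Gronwall inequality in frequency takes the place of the induction on energy in \cite{ST}.

\guide{s:rad} constructs the radiation functional by parallel transport along null rays. This is related to Dollard's modified dynamics \cite{Dol} and to the parametrix of \cite{KR2}. Integrable decay plays a similar role in \cite{Tao3}.

\guide{s:min} uses minimal sets in the sense of Birkhoff to isolate one bubble moving slower than light. Subluminality was introduced in this context by Killip and Visan \cite{KV}, who derived it from the defocusing sign of their equation.

\guide{s:reg} shows that the bubble is smooth. We use an incoming/outgoing decomposition in the manner of \cite{LP,Ens}, and comparison with small solutions outside a cone as in \cite{DKM}.

\guide{s:rig} shows that the bubble decays and moves on a line, and eliminates it by a Carleman estimate. For other forms of unique continuation from infinity see \cite{ASS,AS}.

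\section{Notation, Function Spaces, and Standard Estimates}\label{s:std}

\subsection{Constants}
Implicit constants may depend on $d$, $M$ and $\Lambda$. The exponents $n$ and $\nu$ may be taken arbitrarily large, and constants then depend on them. The letter $\theta$ denotes a small positive exponent. We fix
\[
q=\tfrac{5d}2,\qquad \sigma=\tfrac1{100},
\]
and a smooth function $\zeta$ with $\zeta=0$ for $|x|\le\frac18$ and $\zeta=1$ for $|x|\ge\frac14$. Note that $p\le6$ and $d/p\ge\frac23$.

\subsection{Frequency localization}
Let $D=-i\nabla$. For $h\in\R$ let $P_{<h}=\chi_0(2^{-h}D)$, where $\chi_0$ is smooth, radial, supported in $|\xi|\le1$ and equal to $1$ on $|\xi|\le\frac12$. Put $P_{\ge h}=1-P_{<h}$, and for $k\in\Z$ put $P_k=P_{<k+1}-P_{<k}$ and $\td P_k=\sum_{|j-k|\le2}P_j$. The quantities
\[
[f]_{r,k}=2^{k(d/r-1)}\|P_kf\|_{L^r}
\]
scale like $\|f\|_\cH$. By Bernstein's inequality they decrease in $r$, up to constants. In this notation $\|\phi\|_{S(I)}^2=\sum_k\int_I2^k[\p\phi]_{p,k}^2dt$.

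For $\nu\ge1$ we use frequency envelopes \cite{Tao1} in the form
\[
c_k(f)=\sup_j2^{-\nu(k-j)_+-\sigma(j-k)_+}[f]_{2,j}.
\]
This is the least majorant of $[f]_{2,k}$ satisfying $2^{-\nu}c_k\le c_{k+1}\le2^\sigma c_k$. Hence a bound for $[f]_{2,k}$ by a combination of envelopes and $2^{-\nu k_+}$ is also a bound for $c_k(f)$. We have $\|c_k(f)\|_{\ell^2}\sim\|f\|_\cH$.

If $\|\nabla^ng_h\|_{L^r}\les2^{nh}\gamma_h$ for every $n$, then for $\td r\ge r$ Bernstein's inequality gives
\begin{equation}\label{sum}
\Big\|\int P_kg_h\,dh\Big\|_{L^{\td r}}\les2^{kd(1/r-1/\td r)}\int2^{-n(k-h)_+}\gamma_h\,dh .
\end{equation}

\begin{prop}[Standard Estimates]\label{p:std}\
\begin{itemize}
\item (Products) Suppose $\|H\|_{L^\infty}+\sup_k[\nabla H]_{2,k}\les1$ and $f\in\cH$. For $2\le r\le\infty$ and $m\ge5$,
\begin{align}
[Hf]_{r,k}&\les\textstyle\sum_j2^{-|j-k|}[f]_{r,j},\label{prod}\\
c_k(Hf)&\les2^{\nu m}c_k(f)+2^{-m}\|f\|_\cH\,c_k(\nabla H).\label{tame}
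\end{align}
\item (Moser Estimate) If $|u|\les1$, $\nabla u\in\cH$ and $\Phi$ is smooth, then
\begin{equation}\label{moser}
c_k(\nabla(\Phi\circ u))\les c_k(\nabla u).
\end{equation}
\item (Endpoint Strichartz Estimate \cite{KT}) If $u=\td P_0u$ and $(\p_t+i|D|)u=f+g$ on an interval containing $t_0$, then
\begin{equation}\label{str}
\|u\|_{L^2L^p}\les\|u(t_0)\|_{L^2}+\|f\|_{L^1L^2}+\|g\|_{L^2L^{p'}}.
\end{equation}
\end{itemize}
\end{prop}

\subsection{Wave maps and their symmetries}
Let $G$ be the group of translations and dyadic dilations. For $g=(t,x,r)\in G$, $r\in2^\Z$, put $\phi_g(s,y)=\phi(t+rs,x+ry)$. For any $r>0$ the scaled energy is
\[
e(t,x,r)=e_\phi(t,x,r)=r^{2-d}\int_{B(x,r)}|\p\phi(t)|^2dx\les\|\p\phi(t)\|_{L^d(B(x,r))}^2 .
\]
Let $\cX$ be the set of wave maps on $\R^{d+1}$ satisfying \eqref{Lam}, with the topology of convergence of $(\phi,\p\phi)$ in $C_{loc}(\R;L^2_{loc})$.

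\begin{prop}[Basic Properties of Wave Maps]\label{p:basic}\
\begin{itemize}
\item (Energy) A wave map has $\p\phi\in C(I;L^2_{loc})$ and obeys the local conservation laws for energy and momentum. In particular
\begin{equation}\label{en}
\int_{B(x,r)}|\p\phi(t)|^2\le\int_{B(x,r+|t-s|)}|\p\phi(s)|^2 .
\end{equation}
\item (Compactness) A sequence of wave maps satisfying \eqref{Lam} on intervals which exhaust $\R$ has a subsequence converging, in the above sense, to an element of $\cX$. At each time the gradients converge weakly in $\cH$. Thus $\cX$ is compact and metrizable.
\item (Conditional Uniqueness) Two wave maps with locally finite $S$ norm and the same data in a ball agree in its domain of dependence.
\item (Extension) Suppose $(\phi(0),\p_t\phi(0)):\R^d\to TM$ and $\eta=\|\zeta\p\phi(0)\|_\cH$ is sufficiently small. Then there are $TM$-valued data which agree with these for $|x|\ge1$ and satisfy
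\begin{equation}\label{ext}
\|\p\td\phi(0)\|_\cH\les\eta,\qquad c_k(\p\td\phi(0))\les c_k(\zeta\p\phi(0))+2^{-\nu k_+}.
\end{equation}
\end{itemize}
\end{prop}

Both propositions are proved in Section~\ref{s:tools}.

\section{New Estimates and Intermediate Results}\label{s:new}

\subsection{The gauge and the first order system}
Extend the orthogonal projection $\pi(y)$ onto $T_yM$ to a smooth symmetric matrix function on $\R^N$. Set
\[
Q=\pi(\phi),\qquad\Omega_\alpha=[Q,\p_\alpha Q].
\]
The matrices $\Omega_\alpha$ are antisymmetric. At each time we define
\begin{gather*}
a_k=\sup_j2^{-\sigma|j-k|}[\p\phi]_{\infty,j},\qquad b_k=\sup_j2^{-\sigma|j-k|}2^{\min(j,k)/2}[\p\phi]_{p,j},\\
a=\sup_ka_k,\qquad\beta_k=\sum_{j\le k}b_j^2,\qquad\beta=\sum_jb_j^2.
\end{gather*}
Thus $a$ is the energy dispersion, and
\begin{equation}\label{b}
b_j\le2^{\sigma|j-k|+(j-k)_+/2}b_k,\qquad\int_I\beta\,dt\sim\|\phi\|_{S(I)}^2,\qquad2^{-k}\beta_k\les\|\p\phi\|_\cH^2 .
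\end{equation}
Also $2^{-k}\beta_k\to0$ as $k\to\infty$ at each time. We write $A\psi$ for the collection of all products $A_\alpha\psi_\gamma$. The next statement does not assume that $\phi$ solves an equation.

\begin{prop}[Large Data Gauge]\label{p:gauge}
Let $\phi$ take values in the convex hull of $M$, with $\p\phi\in C(I;L^2_{loc})$ and \eqref{Lam}. There is a map $U:I\times\R^d\to O(N)$, canonically defined up to a constant left factor and compatible with $G$, for which
\[
\psi_\alpha=U\p_\alpha\phi,\qquad A_\alpha=U\Omega_\alpha U^T-\p_\alpha U\,U^T\in\mathfrak{so}(N)
\]
have the following properties at each time.
\begin{itemize}
\item (Equivalence) We have $c_k(\nabla U)\les c_k(\p\phi)\sim c_k(\psi)$. Replacing $\p\phi$ by $\psi$ changes $a_k$ and $b_k$ by bounded factors.
\item (Connection Bounds) With $p_0=2d/(d+2)$, we have $A=\sum_kP_kA$ and
\begin{equation}\label{A}
[A]_{p_0,k}\les1,\qquad[A]_{2,k}\les a_k,\qquad\|P_kA\|_{L^\infty}\les b_k^2.
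\end{equation}
\item (Product Bounds) For $m\ge10$,
\begin{align}
[P_{\ge k-10}A\cdot\psi]_{2,k}&\les b_k^2\,c_k(\psi),\label{hi2}\\
2^{k(d/p'-3/2)}\|P_k(P_{\ge k-m}A\cdot\psi)\|_{L^{p'}}&\les2^{Cm}\,b_k\sup_{j\ge k-m}a_j^\theta.\label{hip}
\end{align}
\item (Continuity) If $\phi_n\to\phi$ as in Proposition~\ref{p:basic}, then along a subsequence, and for a suitable choice of $U$, $(\psi_n,A_n)(t)\to(\psi,A)(t)$ in $L^2_{loc}$ for every $t$.
\end{itemize}
\end{prop}

This is proved in Section~\ref{s:gauge}. It follows that
\begin{equation}\label{Apsi}
\|P_{<k}A\|_{L^\infty}\les\min(2^ka,\beta_k),\qquad[A\psi]_{2,k}\les\beta_k\,c_k(\psi).
\end{equation}

If $\phi$ takes values in $M$, then $Q\p\phi=\p\phi$ and $Q\,\p Q\,Q=0$. Hence $(\p_\alpha+\Omega_\alpha)\p_\gamma\phi=Q\p_\alpha\p_\gamma\phi$. For a wave map this gives the div-curl system familiar from \cite{SS,NSU}:
\begin{equation}\label{dc}
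(\p^\alpha+A^\alpha)\psi_\alpha=0,\qquad(\p_\alpha+A_\alpha)\psi_\gamma=(\p_\gamma+A_\gamma)\psi_\alpha .
\end{equation}
With arrows denoting spatial components, its evolution part is
\begin{equation}\label{sys}
\p_t\psi-(\nabla\cdot\vec\psi,\nabla\psi_0)=\mathbf A\psi:=(\vec A\cdot\vec\psi-A_0\psi_0,\ \vec A\psi_0-A_0\vec\psi).
\end{equation}
The left side generates a unitary group, and the matrix $\mathbf A$ is antisymmetric.

Let $\om$ denote either $\xi/|\xi|$ or the multiplier $D/|D|$, and put
\[
z=\psi_0-\om\cdot\vec\psi,\qquad\psi^\perp=\vec\psi-\om(\om\cdot\vec\psi).
\]
Since $\om\cdot\vec\psi$ is purely imaginary, we recover $\psi-\psi^\perp$ from $z,\bar z$ by multipliers of order $0$. By the spatial curl equation in \eqref{dc}, we recover $\psi^\perp$ from $A\psi$ by multipliers of order $-1$. Therefore
\begin{equation}\label{rec}
[\psi]_{r,k}\les[z]_{r,k}+2^{-k}[A\psi]_{r,k}.
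\end{equation}
From \eqref{sys} we get the half-wave equation
\begin{equation}\label{half}
(\p_t+i|D|)z=\cN:=(1,-\om)\cdot\mathbf A\psi .
\end{equation}

For constant $A$ the right side would equal $-(A_0+\vec A\cdot\om)z+\vec A\cdot\psi^\perp$. In general, let $l\le k-10$ and split $A=A^{lo}+A^{hi}$ with $A^{lo}=P_{<l}A$. Commute $P_k$ and $P_k\om$ with $A^{lo}$, and express $\psi^\perp$ through $A\psi$. The result is the paradifferential equation
\begin{equation}\label{para}
(\p_t+i|D|+\cA)P_kz=f^{lo}+f^{hi},\qquad\cA=A_0^{lo}+\vec A^{lo}\cdot\om,
\end{equation}
where both remainders are fixed by $\td P_k$ and
\begin{equation}\label{rem}
\begin{split}
\|f^{lo}\|_{L^2}&\les2^{-k}\big(\|\nabla A^{lo}\|_{L^\infty}+\|A^{lo}\|_{L^\infty}^2\big)\|\td P_k\psi\|_{L^2},\\
|f^{hi}|&\les2^{kd}\jb{2^k\,\cdot\,}^{-n}*|P_k(A^{hi}\psi)| .
\end{split}
\end{equation}

\subsection{Energy dispersion}
The next two results are proved in Section~\ref{s:disp}.

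\begin{prop}[Dispersed Estimate]\label{p:disp}
There is $\ep_0=\ep_0(\Lambda)>0$ with the following property. Let $\phi$ be a wave map satisfying \eqref{Lam} on a compact interval $J$. Suppose $[\p\phi(t)]_{\infty,k}\le\ep_0$ whenever $t\in J$ and $2^k|J|\ge\ep_0$. Then $\|\phi\|_{S(J)}\les\sup_J\|\p\phi\|_\cH$.
\end{prop}

\begin{prop}[Wave Maps with Finite $S$ Norm]\label{p:fin}\
\begin{itemize}
\item (Propagation) If \eqref{Lam} holds and $s,t\in I$, then
\begin{equation}\label{prop}
c_k(\p\phi(t))\les\exp(C\|\phi\|_{S(I)}^2)\,c_k(\p\phi(s)).
\end{equation}
If $I=[0,\infty)$ and $\|\phi\|_{S(I)}<\infty$, then $\phi$ scatters as in Corollary~\ref{c:main}.
\item (Exterior Comparison) Suppose $\phi\in\cX$ has locally finite $S$ norm and $\eta=\|\zeta\p\phi(0)\|_\cH$ is sufficiently small. Then there is a global wave map $\td\phi$, equal to $\phi$ for $|x|\ge1+|t|$, with
\begin{equation}\label{comp}
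\|\p\td\phi\|_{L^\infty\cH}+\|\td\phi\|_{S(\R)}\les\eta,\quad\sup_tc_k(\p\td\phi(t))\les c_k(\zeta\p\phi(0))+2^{-\nu k_+}.
\end{equation}
\end{itemize}
\end{prop}

\subsection{Radiation and rigidity}
A free wave of unit frequency focused at the origin has size
\[
\Theta_t(x)=\jb t^{-\frac{d-1}2}\jb{|x|-|t|}^{-2d},\qquad\|\Theta_t\|_{L^r}\sim\jb t^{-(d-1)(\frac12-\frac1r)}.
\]
Pairing $z$ with a corrected wave of this kind gives a quantity which converges as $t\to\pm\infty$, at a rate depending only on $\Lambda$.

\begin{prop}[Radiation Functional]\label{p:rad}
To each wave map satisfying \eqref{Lam} on $I\ni0$ one can associate a Lipschitz function $\cR_\phi:I\to\mathbb C^N$ such that
\begin{gather}
\cR_\phi(0)=P_0z(0,0),\qquad|\cR_\phi(t)|\les\int\Theta_t|P_0z(t)|\,dx,\label{R1}\\
|\cR_\phi'(t)|\les\min\big(a(t)\jb t^{-21/20},\ a(t)^{3/2}\jb t^d\big).\label{R2}
\end{gather}
The number $|\cR_\phi(t)|$ is independent of the choice of $U$, and is continuous under the convergence in Proposition~\ref{p:basic}. Moreover
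\begin{equation}\label{R3}
a(t)\les\sup_k[z(t)]_{\infty,k}+a(t)^{3/2}.
\end{equation}
\end{prop}

\begin{prop}[Rigidity]\label{p:rig}
Let $\cK\subset\cX$ be closed and $G$-invariant, and let $\ep_1>0$. Suppose that for every nonconstant $\phi\in\cK$ the set of $g=(t,x,r)\in G$ with $e_\phi(g)>\ep_1$ contains arbitrarily large positive and negative times $t$. Then $\cK$ contains only constant maps.
\end{prop}

Proposition~\ref{p:rad} is proved in Section~\ref{s:rad}, and Proposition~\ref{p:rig} in Sections~\ref{s:min}--\ref{s:rig}.

\section{Proof of the Main Result}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that the theorem fails for some $\Lambda$. Then there are wave maps $\phi_n$ satisfying \eqref{Lam} on compact intervals $I_n$ with $n\le\|\phi_n\|_{S(I_n)}\le\infty$. We regard $G$ as a subset of the hyperbolic half-space $\R^{d+1}\times(0,\infty)$, on which translations and dilations are isometries.

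\step{1}{There are many concentration points}
Call $(t,x,2^{-k})$ \emph{bad} if $t\in I_n$ and $2^{-k}|P_k\p\phi_n(t,x)|>\ep_0$. Suppose the bad points are covered by $L$ unit balls with centers $(t_i,x_i,r_i)$. Cut each time range $|t-t_i|\le Cr_i$ into $O(1/\ep_0)$ pieces of length $\ll\ep_0r_i$. These cuts divide $I_n$ into $O(1+L/\ep_0)$ intervals to which Proposition~\ref{p:disp} applies, so $\|\phi_n\|_{S(I_n)}^2\les1+L/\ep_0$.

Thus the covering numbers tend to infinity. Consequently, for every $L$ and all large $n$, there are $L$ bad points at mutual distance at least $L$.

\step{2}{Few points radiate}
Let $t_*$ be an endpoint of $I_n$, and let $f=(z_n,\p\phi_n)(t_*)$. For $g=(t,x,r)$ with $t\in I_n$ and $r=2^{-k}$ define
\[
\mu(g)=\int\Theta_{(t_*-t)/r}(y)\,r|P_kf(x+ry)|\,dy .
\]
We claim that for each $\eta>0$ there is $L$, independent of $n$, such that $\mu\ge\eta$ cannot hold at $L$ points of mutual distance at least $L$.

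In $\ell^2(\Z;L^2)$, the number $\mu(g)$ is the inner product of the bounded vector $(2^{j(d/2-1)}|P_jf|)_j$ with a vector $v_g$ of norm $\sim1$. The only nonzero entry of $v_g$ is $r^{-d/2}\Theta_{(t_*-t)/r}((\cdot-x)/r)$, in position $k$. It suffices to show that $\langle v_g,v_{g'}\rangle\to0$ as the distance from $g$ to $g'$ tends to infinity. Indeed, summing over the $L$ points then gives $L\eta\les\|\sum v_g\|=o(L)$.

We may assume $k=k'=0$. Up to a small error, we may restrict the two functions to shells of a large fixed thickness. Let the radii be $\tau\le\tau'$, and let $\ell$ be the distance between the centers. Since $t,t'$ lie on the same side of $t_*$, we have $\ell+\tau'-\tau\to\infty$. The shells are then disjoint unless both $\ell$ and $\tau'$ tend to infinity. In that case consider a sphere in the larger shell. By the law of cosines, its part in the other shell has the cosine of the polar angle confined to an interval of length $O(1/\ell)$. This is a vanishing fraction of the sphere, and Cauchy--Schwarz proves the claim.

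\step{3}{A limit without radiation}
Fix $\eta$ and $L'$. By Steps 1 and 2, for large $n$ there is a bad point such that $\mu<\eta$, for both endpoints, throughout its $L'$-neighborhood. We diagonalize and rescale this point to $(0,0,1)$. Then
\[
|P_0\p\phi_n(0,0)|>\ep_0,
\]
while $\mu(g)\to0$ for both endpoints and each fixed $g$ with time in $I_n$.

The intervals $I_n$ exhaust $\R$. Otherwise an endpoint $t_*$ stays bounded along a subsequence. Then $\mu(0,x,r)\to0$ for all $x,r$ implies $\p\phi_n(t_*)\to0$ weakly in $\cH$, hence in $L^2_{loc}$. By \eqref{en} the same is true at time $0$, which is impossible.

A subsequence therefore converges to a nonconstant $\phi\in\cX$. Integrating \eqref{R2} from an endpoint, where \eqref{R1} gives the bound $C\mu(g)$, we find in the limit
\begin{equation}\label{nonrad}
|\cR_{\phi_g}(t)|\le C\jb t^{-1/20}\qquad\text{for all }g\in G,\ t\in\R .
\end{equation}
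Let $\cK$ be the set of all $\phi\in\cX$ satisfying \eqref{nonrad}. It is closed and $G$-invariant.

\step{4}{Concentration persists in $\cK$}
Let $\phi\in\cK$, $T\in\R$, and $a_*=\sup_{t\ge T}a(t)$. For $g$ with time at least $T$, integrate \eqref{R2} for $\phi_g$ over $[0,\infty)$. By \eqref{nonrad} this gives $[z(t)]_{\infty,k}\les a_*^{1+\theta}$ for $t\ge T$. Then \eqref{R3} yields $a_*\les a_*^{1+\theta}$.

If $a_*=0$, then $\phi$ is constant by \eqref{en}. Otherwise $a_*\gtrsim1$. The same argument applies for $t\le T$. Since $[\p\phi(t)]_{\infty,k}^2\les\sup_xe(t,x,2^{-k})$, the set $\cK$ satisfies the hypothesis of Proposition~\ref{p:rig}. This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
If the critical norm is bounded on $[0,T_+)$, then Theorem~\ref{t:main} and \eqref{prop} bound $\p\phi$ in every $\dot H^s$, $s\ge\frac d2-1$. Together with conservation of energy, this lets the classical local theory continue the solution. Parts (2) and (3) follow from the theorem and Propositions~\ref{p:fin} and~\ref{p:basic}, respectively.
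\end{proof}

\section{The Basic Tools}\label{s:tools}

\begin{proof}[Proof of Proposition~\ref{p:std}]
We have $\|P_jH\|_{L^r}\les2^{-jd/r}$ for $r\ge2$. Consider $P_k(HP_jf)$. If $j<k-3$, we place $\td P_kH$ in $L^r$ and $P_jf$ in $L^\infty$, gaining $2^{j-k}$. If $|j-k|\le3$, we use $H\in L^\infty$. If $j>k+3$, we place $\td P_jH$ in $L^2$ and apply Bernstein's inequality to the product, gaining $2^{(k-j)(d/2+d/r-1)}\le2^{k-j}$. This proves \eqref{prod}.

For \eqref{tame}, apply \eqref{prod} to $P_{\ge k-m}f$, and use $\|P_{<k-m}f\|_{L^\infty}\les2^{k-m}\|f\|_\cH$ for the rest. For \eqref{moser}, apply \eqref{sum} to
\[
P_k\Phi(u)=\int P_k\big(\Phi'(P_{<h}u)\,\p_hP_{<h}u\big)dh,\qquad\gamma_h=\|\p_hP_{<h}u\|_{L^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:basic}]
By Sobolev embedding and \eqref{wm}, all second derivatives of $\phi$ are bounded in $L^{d/2}\subset L^2_{loc}$, locally uniformly in time. This gives continuity in time and justifies multiplying \eqref{wm} by $\p\phi$, which is orthogonal to its right side. The conservation laws follow. Compactness follows from the Rellich and Arzel\`a--Ascoli theorems.

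For uniqueness we recall the argument of \cite{SS}. Let $w=\phi-\phi'$. The part of $\p_tw$ normal to $T_\phi M$ is $O(|w||\p\phi'|)$. Since $\mathcal S$ is normal valued,
\[
|\Box w\cdot\p_tw|\les(|\p\phi|^2+|\p\phi'|^2)|w||\p w| .
\]
The first factor lies in $L^1L^d$. We conclude by the energy inequality in truncated cones, the embedding $H^1\subset L^{2d/(d-2)}$, and Gronwall's lemma.

For the extension, write $\phi$ for $\phi(0)$, and let $\bar\phi$ be its mean on $\{\frac14<|x|<1\}$. Choose smooth functions $\zeta_1$ and $\delta$ such that:
\begin{itemize}
\item $\zeta_1=0$ for $|x|\le\frac3{10}$, and $\zeta_1=1$ for $|x|\ge\frac25$;
\item $0\le\delta\le\frac1{20}$, $|\nabla\delta|\le\frac12$, $\delta=\frac1{20}$ for $|x|\le\frac12$, and $\delta=0$ for $|x|\ge1$.
\end{itemize}
Set
\[
u=\bar\phi+\zeta_1(\phi-\bar\phi),\qquad v(x)=\frac1{|B(0,1)|}\int_{B(0,1)}u(x+\delta(x)y)\,dy .
\]
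Poincar\'e's inequality and repeated use of the Leibniz rule show that $\nabla u$ obeys the bounds \eqref{ext}. The maps $x\mapsto x+\delta(x)y$ are uniformly smooth diffeomorphisms, equal to the identity for $|x|\ge1$. Composition with them is bounded on every $H^s$, $s\ge0$, so $\nabla v$ obeys the same bounds.

As in \cite{SU}, Poincar\'e's inequality gives $\operatorname{dist}(v,M)\les\eta$. Indeed, for $|x|\ge\frac12$ the value $v(x)$ is an average of $\phi$ over a ball on which $\|\nabla\phi\|_{L^d}\les\eta$. For $|x|\le\frac12$ it is within $O(\eta)$ of $\bar\phi$, which is itself within $O(\eta)$ of $M$. Let $\td\phi(0)$ be the nearest point projection of $v$, and put $\p_t\td\phi(0)=\pi(\td\phi(0))\zeta\p_t\phi(0)$. Then \eqref{moser} and \eqref{tame} give \eqref{ext}.
\end{proof}

\section{The Gauge Transformation}\label{s:gauge}

Here we prove Proposition~\ref{p:gauge}. Put
\[
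Q^h=P_{<h}Q,\quad\dot Q^h=\p_hQ^h,\quad B^h=[Q^h,\dot Q^h],\quad\Omega^h=[Q^h,\p Q^h].
\]
Call a family $f^h$ \emph{slow} if $|\nabla^nf^h|\les2^{nh}$ for all $n\ge0$. Since $Q\in L^\infty$ and $\p Q\in L^d$, the families $Q^h$, $B^h$, $2^{-h}\p Q^h$ and $2^{-h}\p B^h$ are slow.

\step{1}{Construction}
Following \cite{ST}, we solve
\begin{equation}\label{ode}
\p_hU^h=U^hB^h,
\end{equation}
at first with $U^{h_0}=I$. The solution is orthogonal, because $B^h$ is antisymmetric. From
\[
\p_h\big(\p U^h(U^h)^T\big)=U^h\,\p B^h(U^h)^T
\]
and induction on the number of derivatives, $U^h$ and $2^{-h}\p U^h$ are slow for $h\ge h_0$, uniformly in $h_0$. Letting $h_0\to-\infty$ along a sequence gives a solution with these properties for all $h$.

If $U^h$ and $\td U^h$ are two such solutions, then $\td U^h(U^h)^T$ is independent of $h$ and has gradient $O(2^h)$. It is therefore constant, which is the asserted uniqueness.

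By \eqref{moser}, $\|\dot Q^h\|_{L^2}\les2^{-hd/2}c_h(\p\phi)$, where real indices are rounded to integers. Hence $U^h$ has a limit $U$ as $h\to\infty$, with $\|U-U^h\|_{L^2}\les2^{-hd/2}$.

\step{2}{Equivalence of norms}
Applying \eqref{sum} to \eqref{ode} gives $c_k(\nabla U)\les c_k(\p\phi)$. So \eqref{prod} applies with $H=U$, $U^T$ and $\pi'(\phi)$. This gives the assertion on $a_k$ and $b_k$. It also gives, for $f=\psi$ or $f=\p Q$,
\begin{equation}\label{low}
\|P_{<h}f\|_{L^\infty}\les\min(2^ha_h,2^{h/2}b_h),\qquad\|P_{<h}f\|_{L^q}\les2^{h/10}b_h,
\end{equation}
as well as $\|\dot Q^h\|_{L^p}\les2^{-h(d/p+1/2)}b_h$. By \eqref{tame}, $c_k(\psi)\les c_k(\p\phi)$ and
\[
c_k(\p\phi)\les2^{\nu m}c_k(\psi)+2^{-m}c_k(\p\phi).
\]
The last term is absorbed for $m$ large.

\step{3}{The connection}
Let $A^h=U^h\Omega^h(U^h)^T-\p U^h(U^h)^T$. Then $A^h=O(2^h)$, and $A^h\to A$ in distributions as $h\to\infty$. By \eqref{ode},
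\[
\p_hA^h=U^h\big(2[\dot Q^h,\p Q^h]+[B^h,\Omega^h]\big)(U^h)^T .
\]
This is bilinear in $\dot Q^h$ and $\p Q^h$, with slow coefficients. Hence $2^{-nh}\|\nabla^n\p_hA^h\|_{L^r}$ is bounded by each of the following products, with $r$ given by H\"older's inequality:
\begin{align*}
\|\dot Q^h\|_{L^2}\|\p Q^h\|_{L^d}&\les2^{-hd/2},\\
\|\dot Q^h\|_{L^2}\|\p Q^h\|_{L^\infty}&\les\min\big(2^{h(1-d/2)}a_h,\ 2^{-h(d-1)/2}b_hc_h(\psi)\big),\\
\|\dot Q^h\|_{L^p}\|\p Q^h\|_{L^q}&\les2^{-h(d/p+2/5)}b_h^2 .
\end{align*}
Thus $A=\int\p_hA^h\,dh$ converges in $L^2+L^\infty$, and $P_{<k}A=O(2^k)$. We now use \eqref{sum} and \eqref{b}. Since $d/p+\frac25>1+2\sigma$, we obtain \eqref{A}, and also
\[
\|P_kA\|_{L^2}\les2^{-k(d-1)/2}b_kc_k(\psi).
\]

If $\phi_n\to\phi$, then along a subsequence $U_n^h$, $Q^h_n$, $\dot Q_n^h$ and $\p Q_n^h$ converge locally uniformly. The tails of the $h$-integrals are uniformly small. This proves the continuity statement.

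\step{4}{The products}
Let $j\ge k-10$. Bernstein's inequality and \eqref{low} give
\[
[P_jA\cdot\psi]_{2,k}\les2^{k(\frac d2-\frac35)}\|P_jA\|_{L^2}\|P_{<j+15}\psi\|_{L^q}\les2^{(k-j)(\frac d2-\frac35)}b_j^2c_j(\psi).
\]
As $\frac d2-\frac35>1+3\sigma$, summation in $j$ proves \eqref{hi2}.

Next let $1/p_1=1/p'-1/q$. For $d\ge4$ we have $p_0<p_1<2$, so interpolation in \eqref{A} gives $[A]_{p_1,j}\les a_j^\theta$. For $j\ge k-m$ the contribution of $P_jA$ to \eqref{hip} is at most
\[
C2^{k(d/p'-3/2)}\|P_jA\|_{L^{p_1}}\|P_{<j+m+5}\psi\|_{L^q}\les2^m2^{(k-j)(d/p'-3/2)}a_j^\theta b_j .
\]
Since $d/p'-\frac32>1$, we can again sum in $j$. \qed

\section{Energy Dispersed Wave Maps}\label{s:disp}

\begin{proof}[Proof of Proposition~\ref{p:disp}]
Rescale so that $1\le|J|<2$, and put $\Lambda_0=\sup_J\|\p\phi\|_\cH$. Let $m$ be a large multiple of $4$; the constants below do not depend on it. At frequency $k\ge0$ we split $A$ at $l=k-m$. The hypothesis gives $a_j\les2^m\ep_0^\sigma$ for $j\ge-m$. By \eqref{hip}, if $\ep_0$ is small in terms of $m$, then
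\begin{equation}\label{gap}
2^{k(d/p'-3/2)}\|P_k(A^{hi}\psi)\|_{L^{p'}}\le2^{-m}b_k .
\end{equation}
Let $t_0$ be the left endpoint of $J$. On $J'=[t_0,t_1]\subset J$ put
\[
s_k=\int_{J'}2^k[\psi]_{p,k}^2dt\les2^k|J'|\Lambda_0^2,\qquad\td s_k=\int_{J'}b_k^2\,dt\les\sum_j2^{-2\sigma|j-k|-(j-k)_+}s_j .
\]

\step{1}{Almost conservation at each frequency}
Apply $P_k$ to \eqref{sys} and pair with $P_k\psi$. By antisymmetry, $A^{lo}$ contributes only through $[P_k,\mathbf A^{lo}]$. So \eqref{A}, \eqref{b} and \eqref{gap} give
\[
\Big|\frac d{dt}[\psi]_{2,k}^2\Big|\les\sum_{j\le k-m}2^{j-k}b_j^2+2^{-m}b_k^2\les2^{-m/2}b_k^2 .
\]
For $k\ge2$ it follows that
\begin{equation}\label{ac}
\gamma_k:=\sup_{J'}\sum_{|j-k|\le2}[\psi]_{2,j}^2\les\sum_{|j-k|\le2}[\psi(t_0)]_{2,j}^2+2^{-m/2}\td s_k .
\end{equation}
We also have $\gamma_k\les1$ by \eqref{Lam}.

\step{2}{Strichartz estimates}
Divide $J'$ into $O(1+\sum_{j\le k-m}\td s_j)$ intervals on which $\|A^{lo}\|_{L^1L^\infty}\le1$. On each of them apply \eqref{str} to \eqref{half}, placing $A^{lo}\psi$ in $L^1L^2$ and $A^{hi}\psi$ in $L^2L^{p'}$. Then add the squares. In \eqref{rec} we have $2^{-k/2}[A\psi]_{p,k}\les2^{-m}b_k$, by \eqref{Apsi}, \eqref{gap} and Bernstein's inequality. Altogether,
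\begin{equation}\label{tri}
s_k\les\gamma_k\Big(1+\sum_{j\le k-m}\td s_j\Big)+2^{-m}\td s_k,\qquad k\ge2 .
\end{equation}

\step{3}{Gronwall's inequality in frequency}
We do not yet know that $\sum s_k$ is finite. For $K\in\Z$ let
\[
w_k=2^{-(1+\sigma)(k-K)_+},\qquad X_K=\sum_kw_ks_k .
\]
Then $X_K$ is finite, continuous in $t_1$, and zero at $t_1=t_0$. Also $\sum_kw_k\td s_k\les X_K$.

Multiply \eqref{tri} by $w_k$ and sum. For $k>K+m/4$ we use $\gamma_k\les1$ and exchange the order of summation, which bounds this range by $C(1+2^{-m/4}X_K)$. After absorbing the small terms we get
\[
1+X_K\le C+C\sum_{2\le k\le K+m/4}\gamma_k(1+X_{k-m})\qquad\text{for all }K .
\]
Only indices less than $K$ occur in the $X$'s on the right. The discrete Gronwall inequality and \eqref{ac} give
\[
X_K\le C\exp\Big(C\sum_{2\le k\le K+m/4}\gamma_k\Big)\le C_1\exp\big(C_12^{-m/6}X_K\big).
\]
For large $m$ this excludes the value $X_K=2C_1$. By continuity in $t_1$ we have $X_K\le2C_1$ on $J$, for every $K$.

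Thus $\sum\td s_k\les1$. Returning to \eqref{tri} and \eqref{ac}, we find $\sum s_k\les\Lambda_0^2+2^{-m/2}\sum s_k$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fin}]
By \eqref{sys} and \eqref{Apsi},
\[
c_k(\psi(t))\le c_k(\psi(s))+C\Big|\int_s^t\beta\,c_k(\psi)\,dt'\Big|,
\]
and \eqref{prop} follows. If the $S$ norm is finite, then $A\psi\in L^1\cH$, so $\psi$ is asymptotic in $\cH$ to a solution of the free system. The transverse part of that solution is constant in time. It vanishes because $P_k\psi^\perp\in L^1L^2$. The solution is therefore the gradient of a free wave.

For the comparison map, apply Theorem~\ref{t:small} to the data in \eqref{ext}. Proposition~\ref{p:disp} and \eqref{prop} give \eqref{comp}. Conditional uniqueness shows that $\td\phi=\phi$ outside the cone.
\end{proof}

\section{The Radiation Functional}\label{s:rad}

Here we prove Proposition~\ref{p:rad}. We use \eqref{para} with $k=0$ and the time dependent gap $2^l=2^{-10}\jb t^{-9/10}$. Write $\cA(t,x,\om)$ for the symbol of $\cA$. For $\om\in\mathbb S^{d-1}$ solve
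\[
\p_t\,\cU(t,\om)=-\cA(t,t\om,\om)\,\cU(t,\om),\qquad\cU(0,\om)=I,
\]
and define
\[
\cR_\phi(t)=(2\pi)^{-d}\int\cU(t,\om)^Te^{it|\xi|}\widehat{P_0z}(t,\xi)\,d\xi=\int W(t,x)^*P_0z(t,x)\,dx .
\]
Here $W(t)$ is the kernel of $e^{-it|D|}\cU(t,\om)\td P_0$. A constant change of $U$ rotates $\cR_\phi$. Continuity follows from the last part of Proposition~\ref{p:gauge}, which gives bounded pointwise convergence of $\cA$, and hence of $\cU$.

\step{1}{The test wave}
The matrix $\cU$ is orthogonal. By \eqref{A},
\[
|\nabla_\om^n(\cA(t,t\om,\om))|\les a\jb t^{-1+(n+1)/10}.
\]
Variation of constants and induction give $|\nabla_\om^n\cU|\les\jb t^{n/5}$.

As in \cite{SSS}, decompose the sphere into caps of diameter $\jb t^{-1/2}$. On this scale $\cU$ is uniformly smooth. Integration by parts bounds the contribution to $W$ of the cap centered at $\om$ by
\[
C\jb t^{-\frac{d-1}2}\big(1+|x\cdot\om-t|+\jb t^{-1/2}|x-(x\cdot\om)\om|\big)^{-n}.
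\]
Summing over caps gives $|W(t)|\les\Theta_t$, and \eqref{R1} follows. In the same way $|(\p_t+i|D|)W|\les a\Theta_t$.

\step{2}{The superlinear bound}
By \eqref{A}, $\|P_{<-5}A\|_{L^\infty}+\|P_{\ge-5}A\|_{L^2}\les a$. For any $j$ we have
\[
\|P_0(A\psi)\|_{L^\infty}\les a^2+a\|P_{<j}\psi\|_{L^\infty}+a\|P_{\ge j}\psi\|_{L^2}.
\]
Taking $2^j\sim a^{-1/2}$ bounds the right side by $Ca^{3/2}$. By scaling and \eqref{rec} we get \eqref{R3}. By \eqref{half} and Step 1 we get $|\cR'_\phi|\les a^{3/2}\|\Theta_t\|_{L^1}$, which is the second bound in \eqref{R2}.

\step{3}{The low frequency connection}
By \eqref{para},
\begin{multline*}
\cR_\phi'=(2\pi)^{-d}\int\cU^Te^{it|\xi|}\Big(\cA(t,t\om,\om)\widehat{P_0z}-\widehat{\cA P_0z}\Big)d\xi+\int W^*(f^{lo}+f^{hi})\,dx .
\end{multline*}
Expand $A^{lo}$ in its Fourier variable $\eta$, where $|\eta|\le2^l$. For $|\xi|\sim1$,
\[
\Big|\cU\big(t,\tfrac{\xi+\eta}{|\xi+\eta|}\big)e^{it|\xi+\eta|}-\cU(t,\om)e^{it|\xi|+it\om\cdot\eta}\Big|\les2^l\jb t^{1/5}+|t|2^{2l}\les\jb t^{-7/10}.
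\]
With the second expression in place of the first, the two terms in the $\xi$-integral cancel exactly. By \eqref{A}, $\|\widehat{A^{lo}}\|_{L^1}\les2^la$. Hence that integral is $O(a\jb t^{-8/5})$. By \eqref{rem}, the term $f^{lo}$ contributes $O(a2^{2l})=O(a\jb t^{-9/5})$.

\step{4}{The high frequency connection}
A unit shell occupies a fraction $O(2^j)$ of any ball of radius $2^{-j}\ge1$. Since $|P_jf|^2\les2^{jd}\jb{2^j\,\cdot\,}^{-n}*|P_jf|^2$, this gives
\[
\|\Theta_tP_jf\|_{L^2}\les\jb t^{-\frac{d-1}2}2^{\frac12\min(j,0)}\|P_jf\|_{L^2}.
\]
Summing in $j$, and using $d\ge4$,
\begin{equation}\label{trace}
\|\Theta_tP_{\ge l}f\|_{L^2}\les\jb t^{-\frac{d-1}2}2^{-\frac{d-3}2l}\sup_j[f]_{2,j}\les\jb t^{-21/20}\sup_j[f]_{2,j}.
\end{equation}
Inside $P_0$ we may replace $A^{hi}\psi$ by
\[
P_{<-5}A^{hi}\cdot\td P_0\psi+P_{\ge-5}A\cdot P_{\ge l}\psi+P_{\ge-5}A\cdot P_{<l}\psi .
\]
Convolution with a rapidly decreasing kernel preserves the size of $\Theta_t$. By \eqref{rem}, it therefore suffices to integrate the absolute values of these three terms against $\Theta_t$. The first two give $O(a\jb t^{-21/20})$, by \eqref{trace} and Cauchy--Schwarz. The third gives at most
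\[
\|P_{\ge-5}A\|_{L^{p_0}}\|P_{<l}\psi\|_{L^\infty}\|\Theta_t\|_{L^{p_0'}}\les a\jb t^{-\frac9{10}-\frac{d-1}d}.
\]
This completes the proof of \eqref{R2}. \qed

\section{Structure of Minimal Sets}\label{s:min}

We begin the proof of Proposition~\ref{p:rig}. Suppose that $\cK$ contains a nonconstant map. Every nonconstant orbit in $\cK$ meets the compact set $\{e_\phi(0,0,1)\ge\ep_1\}$. By Zorn's lemma there is a minimal closed invariant set $\cM\subset\cK$ which meets it. Every nonconstant element of $\cM$ then has dense orbit. Put
\[
\cB_\ep=\{\phi\in\cM:\ e_\phi(0,0,1)\ge\ep\}.
\]
Compactness of $\cB_\ep$ gives the following recurrence property.
\begin{enumerate}
\item[(R)] For each nonempty open $O\subset\cM$ and each $\ep>0$ there is a finite set $\Gamma\subset G$ such that every $\phi\in\cB_\ep$ has $\phi_g\in O$ for some $g\in\Gamma$.
\end{enumerate}
Let $\Lambda_*=\sup_{\phi\in\cM}\|\p\phi(0)\|_\cH$. By density and lower semicontinuity,
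\begin{equation}\label{same}
\sup_t\|\p\phi(t)\|_\cH=\Lambda_*\qquad\text{for every nonconstant }\phi\in\cM .
\end{equation}

\begin{lem}[Localization]\label{l:loc}
For all $\ep,T>0$,
\begin{equation}\label{tail}
\sup_{\cB_\ep}\|\phi\|_{S([-T,T])}<\infty,\qquad\lim_{R\to\infty}\sup_{\cB_\ep}\|\zeta(\cdot/R)\p\phi(0)\|_\cH=0 .
\end{equation}
Moreover, for $\phi\in\cM$,
\begin{equation}\label{one}
e(t,x,r)\ge\ep,\quad e(t,x',r')\ge\ep\qquad\Longrightarrow\qquad r'+|x-x'|\le C_\ep r .
\end{equation}
\end{lem}

\begin{proof}
Let $\phi\in\cB_\ep$ and $|t|\le T+1$. By \eqref{en}, $\int_{B(0,T+2)}|\p\phi(t)|^2\ge\ep$. The frequencies above $K$ have $L^2$ norm $O(K^{1-d/2})$. Hence there are $K,c>0$, depending only on $\ep$ and $T$, with $\|1_{|D|\le K}\p\phi(t)\|_\cH\ge c$.

We claim that $[\p\phi(t)]_{\infty,k}\to0$ as $k\to\infty$, uniformly for $\phi\in\cB_\ep$ and $|t|\le T$. Otherwise, rescaling at a sequence of offending points gives a nonconstant limit in $\cM$. The rescaled low frequency parts tend weakly to zero. The limit therefore has norm at most $(\Lambda_*^2-c^2)^{1/2}$ at every time, contrary to \eqref{same}. Proposition~\ref{p:disp} now applies on intervals of a fixed short length, and gives the first part of \eqref{tail}.

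Given a small $\eta>0$, choose $\phi^0\in\cM$ with $\|\p\phi^0(0)\|_\cH^2>\Lambda_*^2-\eta^2$. On the nonempty open set
\[
O=\{\phi\in\cM:\ \langle\p\phi(0),\p\phi^0(0)\rangle_\cH>\Lambda_*^2-\eta^2\}
\]
we have $\|\p\phi(0)-\p\phi^0(0)\|_\cH\le2\eta$. So there is one radius $R$ with $\|\zeta(\cdot/R)\p\phi(0)\|_\cH\les\eta$ on $O$. By exterior comparison, each element of $O$ agrees for $|x|\ge R+|t|$ with a map of norm $O(\eta)$. Property (R) gives the second part of \eqref{tail}.

For \eqref{one}, choose $R$ so that the exterior of $B(x,Rr)$ contributes less than $\ep/2$ to any scaled energy at time $t$. Then $B(x',r')$ meets this ball, and $(Rr/r')^{d-2}\gtrsim\ep$.
\end{proof}

By \eqref{en} and \eqref{one}, a fixed $\phi\in\cM$ has \emph{no collapse}: on a bounded time interval, the radii with $e(t,x,r)\ge\ep$ are bounded below.

Next we show that concentration is present at every time. By the hypothesis on $\cK$ and compactness, there is a finite subset of $G$, with times at least $1$, such that each $\phi\in\cB_{\ep_1}$ has $\phi_g\in\cB_{\ep_1}$ for one of its elements $g$. Iterating, we obtain points with
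\[
e(t_j,x_j,r_j)\ge\ep_1,\qquad r_j\le t_{j+1}-t_j\le Cr_j .
\]
Since there is no collapse, $t_j\to\infty$. For $t\in[t_j,t_{j+1}]$, \eqref{en} gives $e(t,x_j,C'r_j)\gtrsim\ep_1$. We argue in the same way for negative times.

We may thus fix $\ep_2>0$ as follows. Call $g\in G$ a \emph{bubble} of $\phi$ if $e_\phi(g)>\ep_2$; this is an open condition on $\phi$. Then every nonconstant $\phi\in\cM$ has a bubble $(t,x(t),\la(t))$ at every time $t$.

Any two bubbles $(t,x,r)$ and $(t',x',r')$ satisfy
\begin{gather}
r'\le\eta|t-t'|+C_\eta r\qquad\text{for every }\eta>0,\label{scale}\\
|x-x'|\le|t-t'|+C_0(r+r').\label{speed}
\end{gather}
Indeed, if $r'\ge\eta|t-t'|$, then $e(t,x',r'+|t-t'|)\gtrsim\eta^{d-2}$ by \eqref{en} for $\eta\le1$, and \eqref{one} gives \eqref{scale}. By \eqref{tail} and exterior comparison, no bubble lies entirely outside the cone emanating from $B(x,Cr)$. This gives \eqref{speed}.

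\begin{lem}[Subluminality]\label{l:sub}
There is $\delta\in(0,1)$ such that any two bubbles of an element of $\cM$ satisfy
\begin{equation}\label{sub}
|x-x'|\le(1-\delta)|t-t'|+Cr .
\end{equation}
\end{lem}

\begin{proof}
We first show that some element has two bubbles with
\begin{equation}\label{pair}
|x-x'|<|t-t'|-2C_0(r+r').
\end{equation}
In Steps 1 and 2 we assume that this never happens.

\step{1}{Constancy in null half-spaces}
Some $\phi\in\cB_{\ep_2}$ has no bubble with $t\ge0$ and $r\le\frac12$. Otherwise compactness would let us choose such a bubble from a fixed finite subset of $G$, and iteration would produce collapse in finite time.

Fix this $\phi$. By \eqref{speed} and the failure of \eqref{pair}, its bubbles with $t\ge0$ satisfy $\big||x|-t\big|\les r$. By exterior comparison, $\p\phi\in L^2L^{2d}$ on some region $\{t>0,\ |x|>t+R\}$.

Consider all limits of sequences $\phi_{g_j}$ with $t_j\to\infty$ and $t_j/r_j\to\infty$. They form a closed invariant set, which contains a nonconstant map by \eqref{scale}. This set is therefore $\cM$. Let $\phi'=\lim\phi_{g_j}$ have the bubble $(0,0,1)$. Then $g_j$ is a bubble of $\phi$ for large $j$. Along a subsequence the rescaled exterior regions converge to a half-space $\{x\cdot\om>t+c\}$, $|\om|=1$. The $L^2L^{2d}$ norm is scale invariant, and its part over $t>t_j/2$ tends to zero. So $\p\phi'=0$ in this half-space.

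The same argument applies with time reversed. For any nonconstant $\phi\in\cM$ we conclude that
\[
\operatorname{supp}\p\phi\subset\{x\cdot\om\le t+c\}\cap\{x\cdot\om'\ge t-c\}
\]
for some $c>0$ and unit vectors $\om,\om'$.

\step{2}{Elimination of a null slab}
By \eqref{scale} and \eqref{speed}, the support condition forces $x(t)/t\to\om'$ as $t\to\infty$, and $x(t)/t\to\om$ as $t\to-\infty$. The failure of \eqref{pair} gives $|x(t)-x(-t)|\ge2t-o(t)$. Hence $\om=\om'$, and $\p\phi(t)$ is supported in a slab of width $2c$.

The $d$-th order finite difference of $\p\phi(t)$ with step $3c\om$ is bounded in $L^2$ by $C\|\p\phi(t)\|_\cH$. Its terms have disjoint supports, so the energy is finite and bounded in time. The conservation laws give
\[
\frac d{dt}\int(x\cdot\om-t)|\p\phi|^2dx=-\int|(\p_t+\om\cdot\nabla)\phi|^2+|\nabla_{\om^\perp}\phi|^2\,dx .
\]
The right side is a combination of energy and momentum, hence constant. The integral on the left is bounded. Therefore $\nabla_{\om^\perp}\phi=0$. Since $\p\phi(t)\in L^d$, the map is constant, a contradiction.

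\step{3}{Recurrence}
We now have a pair satisfying \eqref{pair}. By (R) there is $L$ such that, for each nonconstant $\phi\in\cM$ and each time $s$, the interval
\[
J_s=[s-L\la(s),s+L\la(s)]
\]
contains the times of such a pair of bubbles of $\phi$, with radii at least $\la(s)/L$.

Let $t<t'$. If $t'-t\les r$, then \eqref{sub} follows from \eqref{scale} and \eqref{speed}. Otherwise \eqref{scale} shows that $J_s\subset[t,t']$ for $s$ in the middle third. By Vitali's lemma, finitely many disjoint $J_s$ have total length $\gtrsim t'-t$. Use \eqref{pair} within each of their pairs, and \eqref{speed} across the remaining gaps. This gives
\[
|x-x'|\le(1-2\delta)(t'-t)+C_0(r+r')
\]
for a fixed $\delta>0$. Finally \eqref{scale} removes $r'$.
\end{proof}

\section{Regularity of the Bubble}\label{s:reg}

\begin{prop}\label{p:reg}
Every nonconstant $\phi\in\cM$ is smooth, and
\begin{equation}\label{symb}
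|\p^n\phi(t,x)|\les\big(\la(t)+|x-x(t)|\big)^{-n},\qquad n\ge1 .
\end{equation}
\end{prop}

The reason is that every null ray escapes from a subluminal bubble, while no wave reaches null infinity. In this section $k\ge0$, and \emph{negligible} means $O(2^{-nk})$ in $L^2$ for every $n$. We use repeatedly that smooth homogeneous multipliers at frequency $2^k$, applied to a bounded element of $L^2$ or $\cH$, are negligible at distance $1$ from its support.

\subsection{Incoming and outgoing waves}
The translation representation
\[
\cT v(s,\om)=c_d\int_0^\infty e^{i\rho s}\,\widehat v(\rho\om)\,\rho^{\frac{d-1}2}d\rho
\]
is an isometry of $L^2(\R^d)$ into $L^2(\R\times\mathbb S^{d-1})$. It turns $e^{-it|D|}$ into translation by $t$. Stationary phase, applied on a dense set, gives the usual description of the radiation field:
\begin{equation}\label{field}
\lim_{t\to\pm\infty}\|e^{-it|D|}v\|_{L^2(|x|>|t|-1)}=\|\cT v\|_{L^2(\pm s>-1)}.
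\end{equation}
Let $\chi_++\chi_-=1$ be a smooth partition of $\R$ with $\chi_\pm$ supported in $\{\pm s\ge-1\}$. Define the self-adjoint operators
\[
\cP^\pm_k(t)=\td P_k\,\cT^*\chi_\pm(s-t)\,\cT\td P_k .
\]
They are uniformly bounded, they commute with $\om$ and with $\p_t+i|D|$, and $(\cP_k^++\cP^-_k)P_k=P_k$.

We have $\cT\td P_kv(s,\om)=2^{k(d+1)/2}\int\kappa(2^k(s-\om\cdot y))v(y)\,dy$ with $\kappa$ a Schwartz function. So, on functions supported in a fixed ball and for bounded $t$, $\cP^\pm_k(t)$ is a semiclassical pseudodifferential operator with parameter $2^{-k}$. Its principal symbol is $\chi_\pm(\om\cdot y-t)$ times the symbol of $\td P_k^2$. We need three consequences.
\begin{enumerate}
\item[(P1)] If $v$ is bounded in $L^2$ and supported in $B(0,R)$, then $\cP_k^\pm(t)v$ is negligible outside $B(0,R+1)$.
\item[(P2)] If in addition $\pm t\ge R+2$, then $\cP_k^\pm(t)v$ is negligible.
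\item[(P3)] If $H\in C_0(\R^d)$, then $\|[\cP_k^\pm(t),H]\|_{L^2\to L^2}\to0$ as $k\to\infty$.
\end{enumerate}
The first is pseudolocality, and the second follows from the decay of $\kappa$. For the third we may take $H\in C_c^\infty$ real. Then $\cP_k^\pm H$ has real principal symbol, so it differs from its adjoint by $O(2^{-k})$.

\subsection{Two auxiliary maps}
Put $T=10/\delta$, and let $\eta>0$ be small. Let $\phi\in\cM$ have $x(0)=0$, and suppose that $\la(0)$ is sufficiently small in terms of $\eta$. By \eqref{sub}, \eqref{scale} and \eqref{tail},
\begin{equation}\label{setup}
|x(\pm T)|\le T-9,\quad\la(\pm T)\le1,\quad\|\zeta(\cdot-x(\pm T))\p\phi(\pm T)\|_\cH\le\eta .
\end{equation}
Let $\phi^\pm$ be the comparison maps, which equal $\phi$ for $|x-x(\pm T)|\ge1+|t\mp T|$. We form a map $\phi^*$ in one of two ways, interpolating in $\R^N$ by smooth cutoffs in time.
\begin{enumerate}
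\item[(I)] $\phi^*=\phi$ for $|t|\le T$, and $\phi^*=\phi^\pm$ for $\pm t\ge T+1$. This is a wave map outside $\Sigma=\{T\le|t|\le T+1,\ |x|\le|t|-8\}$.
\item[(II)] $\phi^*=\phi^\pm$ for $\pm t\ge1$. This is a wave map outside $\Sigma=\{|t|\le1,\ |x|\le2T\}$, and it equals $\phi$ for $|t|\le1$, $|x|\ge2T$.
\end{enumerate}

The maps being interpolated differ only on a bounded set. Poincar\'e's inequality therefore controls the terms in which a cutoff is differentiated. Put $\bar c_k=\sup_tc_k(\p\phi^*(t))$. In case (I), \eqref{prop} and \eqref{comp} give
\begin{equation}\label{I}
\|\phi^*\|_{S(\R)}<\infty,\qquad\bar c_k\le C_\phi\big(c_k(\p\phi(0))+2^{-\nu k}\big).
\end{equation}
For dyadic $R$ define $Y_k(t,R)=c_k(\zeta\,\p\phi_g(0))$, where $g=(t,x(t),R)$. In case (II), with constants independent of $\phi$ and $\eta$,
\begin{equation}\label{II}
\|\p\phi^*\|_{L^\infty\cH}+\|\phi^*\|_{S(\R)}\les\eta,\qquad\bar c_k\les\max_\pm Y_k(\pm T,1)+2^{-\nu k}.
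\end{equation}

From now on $U,\psi,A,z,b_k,\beta$ refer to $\phi^*$. The equations \eqref{dc} hold up to sources which are supported in $\Sigma$ and bounded in $L^\infty L^2$. At frequency $2^k$ they add a term, denoted $\cF_k$, to \eqref{half}, to \eqref{para}, and to the formula for $\psi^\perp$. This term vanishes outside the time range of $\Sigma$. It is negligible at distance $1$ from the time slices of $\Sigma$.

Let $y^\pm_k(t)=\cP_k^\pm(t)P_kz(t)$. We claim that in both cases
\begin{equation}\label{inf}
\limsup_{t\to\pm\infty}\|y_k^\pm(t)\|_{L^2}\les2^{-nk}.
\end{equation}
Since $\phi^*$ has finite $S$ norm, $e^{it|D|}P_kz(t)$ converges in $L^2$. By \eqref{field}, it suffices to bound $P_kz(t)$ on $|x|>|t|-1$. For large $|t|$ we have $\phi^*=\phi$ on $|x|\ge|t|-8$. By \eqref{sub} and \eqref{scale}, the distance from $x(t)$ to this region is $\gg\la(t)$. Then \eqref{tail} and \eqref{prod} show that $\psi(t)$ is the sum of a function supported in $|x|\le|t|-8$ and a function which is $o(1)$ in $\cH$. This proves \eqref{inf}.

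\subsection{Proof of Proposition~\ref{p:reg}}\

\step{1}{Smoothness}
After a symmetry, any nonconstant $\phi\in\cM$ satisfies \eqref{setup}. We use (I), allowing constants to depend on $\phi$. Apply $\cP^\pm_k$ to \eqref{para} with $l=k-10$:
\[
(\p_t+i|D|+\cA)y_k^\pm=[\cA,\cP^\pm_k]P_kz+\cP_k^\pm(f^{lo}+f^{hi})+\cP_k^\pm\cF_k .
\]
For $\pm t\ge0$ the last term is negligible by (P2). By \eqref{rem} and \eqref{hi2}, the other terms on the right have $L^2$ norm $\les2^{-k(d/2-1)}\kappa_k(t)\bar c_k$, where
\[
\kappa_k=\|[\cP^\pm_k,A^{lo}]\|_{L^2\to L^2}+2^{-k}\big(\|\nabla A^{lo}\|_{L^\infty}+\|A^{lo}\|_{L^\infty}^2\big)+b_k^2\les\beta .
\]
When $\beta(t)<\infty$, \eqref{A} shows that $A^{lo}(t)\to A(t)$ in $C_0(\R^d)$. So $\kappa_k(t)\to0$ by (P3), and $\int\kappa_k\,dt\to0$ by dominated convergence.

Since $\|\cA\|_{L^2\to L^2}\les\beta\in L^1$, Gronwall's inequality from $t=\pm\infty$ and \eqref{inf} bound $y_k^\pm(0)$. Adding the two signs, and using \eqref{rec}, \eqref{Apsi} and \eqref{I}, we find
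\[
[\psi(0)]_{2,k}\le o(1)\,c_k(\psi(0))+C2^{-\nu k}\qquad(k\to\infty).
\]
Enlarging $C$, we get $[\psi(0)]_{2,k}\le\frac12c_k(\psi(0))+C2^{-\nu k_+}$ for all $k\in\Z$. Passing to envelopes and absorbing gives $c_k(\p\phi(0))\le C_\phi2^{-\nu k}$.

\step{2}{Uniformity}
The nonconstant maps form an open subset of the compact metric space $\cM$. By Step 1 it is covered by the closed sets
\[
\{\phi:\ c_k(\p\phi(0))\le L2^{-\nu k}\text{ for all }k\ge0\},\qquad L=1,2,\dots
\]
By Baire's theorem one of them has nonempty interior. Then (R), \eqref{tail} and \eqref{prop} give
\begin{equation}\label{core}
c_k(\p\phi(0))\les2^{-\nu k}\qquad\text{uniformly for }\phi\in\cB_{\ep_2}.
\end{equation}

\step{3}{The exterior region}
We now use (II). By \eqref{half}, \eqref{inf} and Duhamel's formula, up to a negligible error,
\[
y_k^\pm(0)=-\int_0^{\pm\infty}e^{it|D|}\cP_k^\pm(t)(P_k\cN+\cF_k)\,dt .
\]
By (P1) and finite speed of propagation, the contribution of $\cF_k$ is negligible for $|x|\ge3T$. By \eqref{Apsi} and \eqref{II}, $\int[\cN]_{2,k}\,dt\les\eta^2\bar c_k$. By \eqref{b}, also $2^{-k}[A\psi(0)]_{2,k}\les\eta^2\bar c_k$. Recovering $\psi$ from $z$ and $\psi^\perp$, we obtain
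\[
2^{k(d/2-1)}\|P_k\psi(0)\|_{L^2(|x|\ge4T)}\les\eta^2\bar c_k+2^{-\nu k}.
\]

Fix a dyadic $K\ge32T$. The same bound then holds for $c_k(\zeta(\cdot/K)\psi(0))$. On the support of this cutoff $\p\phi(0)=U^T\psi(0)$. Hence \eqref{tame} and \eqref{II} give $Y_k(0,K)\les\eta\bar c_k+2^{-\nu k}$. Choose $\eta$ small in terms of $\nu$, and undo the normalization. We find $R_1$ such that
\[
Y_k(t,KR)\le\tfrac12\max_\pm Y_k(t\pm TR,R)+C2^{-\nu k}\qquad\text{if }R\ge R_1\la(t).
\]
Here $R\ge\la(t\pm TR)$ by \eqref{setup}. For $\la(t)\le R\le KR_1\la(t)$ we have $Y_k(t,R)\les2^{-\nu k}$ by \eqref{core}.

The supremum of $Y_k(t,R)$ over all $t$ and all $R\ge\la(t)$ is finite by \eqref{Lam}. By the last two bounds it is $O(2^{-\nu k})$. As $\nu$ is arbitrary, this and \eqref{core} give \eqref{symb} for the spatial derivatives of $\p\phi$. Further time derivatives are obtained from \eqref{wm}. \qed

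\section{Decay and Rigidity}\label{s:rig}

We first select an element of $\cM$ whose scale is bounded above. Take any nonconstant element. By \eqref{scale}, the function $\la(t)-|t|/j$ has a finite positive supremum. If it attains half of that value at $t_j$, then
\[
\la(t)\le2\la(t_j)+|t-t_j|/j .
\]
Rescale at these bubbles and let $j\to\infty$. After one more dilation we obtain a nonconstant $\phi\in\cM$ with $\la(t)\le1$ for all $t$. We fix this map and write $\rho=|x-x(t)|$. By \eqref{sub},
\begin{equation}\label{curve}
|x(t)-x(s)|\le(1-\delta)|t-s|+C .
\end{equation}

\subsection{Spatial decay}

\begin{lem}\label{l:decay}
For $\rho\ge1$ we have $|\p\phi|\les\rho^{-d+5/4}$.
\end{lem}

\begin{proof}
Let $\cE(r)=\sup\{e(t,x,r'):(t,x)\in\R^{d+1},\ r'\ge r\}$. By \eqref{one}, $\cE(r)\to0$ as $r\to\infty$. We claim that at any point with $\rho=r\ge1$, and for any $K\ge1$,
\begin{equation}\label{claim}
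r|\p\phi|\les K^{-n}+K^{2d}\cE(r).
\end{equation}
Translate the point to the origin. By \eqref{symb} we may assume that $K$ is large. The frequencies $2^k\ge K/r$ contribute $O(K^{-n})$, by \eqref{symb} on $B(0,r/2)$ and the $L^d$ bound elsewhere.

For $2^k<K/r$ we use Duhamel's formula from time $-T$, where $T=K^22^{-k}\ge Kr$. It expresses $P_k\p\phi(0,0)$ through $\p\phi(-T)$ and $\Box\phi$, with kernels bounded by $C2^{kd}\jb{2^k(|y|-|t|)}^{-n}$. Since $|\Box\phi|\les|\p\phi|^2$, the inhomogeneous term is at most
\[
CT\,2^{kd}\,T^{d-2}\cE(r)=C2^kK^{2d-2}\cE(r).
\]
In the homogeneous term insert a smooth cutoff to $\big||y|-T\big|\le\delta T/4$. There $\rho(-T,y)\ge\delta T/2$ by \eqref{curve}, so $|\nabla^n\p\phi|\les T^{-n-1}$. Repeated integration by parts bounds this part by $C2^k(2^kT)^{-n}$. The complementary part obeys the same bound, by the decay of the kernel. Summing in $k$ proves \eqref{claim}.

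Taking $K$ to be a small negative power of $\cE(r)$, we get $\rho|\p\phi|\les_\theta\cE(\rho)^{1-\theta}$ for every $\theta>0$. Splitting a ball into its parts with $\rho\le r$ and $\rho>r$ now gives
\[
\cE(Lr)\le CL^{2-d}\cE(r)+C\cE(r)^{3/2},\qquad L,r\ge1 .
\]
Given $\theta$, fix $L$ large. For all large $r$ the right side is at most $L^{2-d+\theta}\cE(r)$. Hence $\cE(r)\les_\theta r^{2-d+\theta}$, and the lemma follows.
\end{proof}

Thus $\phi$ has finite, positive, conserved energy, and a fixed ball $B(x(t),R)$ contains half of it. By \eqref{one}, $\la(t)\gtrsim1$.

Since $d\ge4$, the lemma also shows that $\int\rho|\p\phi|^2dx$ is bounded in time. The moment $\int x|\p\phi|^2dx$ is affine in $t$, by conservation of momentum. Therefore $x(t)=vt+O(1)$, and $|v|<1$ by \eqref{curve}. A Lorentz transformation produces a nonconstant smooth solution of \eqref{wm} on $\R^{d+1}$ with
\begin{equation}\label{final}
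|\p\phi|\les w^{-d+5/4},\qquad|\p^n\phi|\les w^{-n}\quad(n\ge1),\qquad w=1+|x| .
\end{equation}
It remains to show that there is no such solution.

\subsection{A Carleman estimate}
For a bounded function of time, let $\operatorname{Av}$ be the limit of $\frac1{2T}\int_{-T}^T$ along a fixed ultrafilter as $T\to\infty$. It is positive and translation invariant, and it annihilates derivatives of bounded functions. Put
\[
\langle f,g\rangle=\int_{\R^d}\operatorname{Av}(f\cdot g)\,dx,\qquad\|f\|^2=\langle f,f\rangle .
\]
All functions below have derivatives bounded uniformly in time. So $\operatorname{Av}$ commutes with spatial derivatives, and convolution in time with an $L^1$ kernel is bounded for $\|\cdot\|$.

\begin{lem}\label{l:carl}
Let $\tau\ge1$. Suppose that $v$ is smooth and vanishes for $|x|\le1/\tau$, and that $v$ and its derivatives decay rapidly in $x$, uniformly in $t$. Then, with $C$ independent of $\tau$,
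\begin{equation}\label{carl}
\tau\|w^{\tau-1/2}\p v\|^2+\tau^3\|w^{\tau-3/2}v\|^2\le C\|w^{\tau+1}\Box v\|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $r=|x|$, $u=w^\tau v$ and $X=r\p_r+\frac{d-2}2$. Then
\[
w^\tau\Box v=\Box u-\frac{2\tau}{rw}Xu+hu,\qquad h=\frac{\tau^2}{w^2}-\frac\tau{rw^2}.
\]
Integration by parts gives $\langle\Delta u,Xu\rangle=0$ and $\langle\p_t^2u,Xu\rangle=\|\p_tu\|^2$. Hence
\[
-\langle w^\tau\Box v,Xu\rangle=\|\p_tu\|^2+\Big\langle\frac{2\tau}{rw}Xu,Xu\Big\rangle+\Big\langle\frac{(r^2h)'}{2r}u,u\Big\rangle .
\]
For $\tau r\ge1$ we have $(r^2h)'=(2\tau^2r-\tau+\tau r)/w^3\ge\tau^2r/w^3$. By Cauchy--Schwarz,
\[
\|w^\tau\p_tv\|^2+\tfrac12\tau^2\|w^{\tau-3/2}v\|^2\le\tfrac1{8\tau}\|w^{\tau+1}\Box v\|^2 .
\]
Finally, pairing $\Box v$ with $w^{2\tau-1}v$ gives
\[
\|w^{\tau-1/2}\nabla v\|^2\les\|w^\tau\p_tv\|^2+\tau^2\|w^{\tau-3/2}v\|^2+\tau^{-2}\|w^{\tau+1}\Box v\|^2 .\qedhere
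\]
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{p:rig}}
Let $\phi$ satisfy \eqref{final}, and put $V=\p_t\phi$. Interpolation on unit balls gives $|V|+|\p V|\les w^{-d+5/4}$. Differentiating \eqref{wm}, and using $d-\frac54\ge\frac52$, we have
\begin{equation}\label{lin}
|\Box V|\les w^{-5/2}|\p V|+w^{-5}|V| .
\end{equation}
For $0<\ep\le1$ let $\chi_\ep(x)$ be smooth, equal to $0$ for $|x|\le\ep$ and to $1$ for $|x|\ge2\ep$.

\step{1}{The estimate applies to $\chi_\ep V$}
Let $\kappa$ be a Schwartz function of time with $\widehat\kappa=1$ near $0$. Put $\kappa_L=L^{-1}\kappa(\cdot/L)$ and
\[
v_L=\chi_\ep(V-\kappa_L*V).
\]
For every $n\ge2$, $v_L$ is the convolution in time of $\chi_\ep\p_t^nV$ with an integrable kernel. By \eqref{final}, it decays rapidly in $x$ together with its derivatives. So \eqref{carl} holds for $v_L$ when $\tau\ge1/\ep$, and its right side is at most $C\|w^{\tau+1}\Box(\chi_\ep V)\|^2$.

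Since $\phi$ is bounded, $\kappa_L*V=\kappa_L'*\phi$ and its derivatives tend to zero uniformly as $L\to\infty$. By Fatou's lemma, \eqref{carl} holds for $v=\chi_\ep V$.

\step{2}{Rapid decay}
Put $Z(\tau)=\|w^{\tau-1/2}\p V\|+\|w^{\tau-3/2}V\|$. Then $Z(0)<\infty$. By \eqref{lin},
\[
\|w^{\tau+1}\Box V\|\les Z(\tau-1).
\]
Step 1 with $\ep=1$ and induction show that $Z(\tau)<\infty$ for all $\tau$.

\step{3}{Vanishing}
Let $Z_\ep(\tau)$ be defined like $Z(\tau)$, with integration restricted to $|x|>2\ep$. For $\tau\ge1/\ep$, Step 1 and \eqref{lin} give
\[
\tau Z_\ep(\tau)^2\le CZ_\ep(\tau)^2+C_\ep(1+2\ep)^{2\tau}.
\]
Absorbing the first term on the right and letting $\tau\to\infty$, we get $\operatorname{Av}|V|^2=0$ for $|x|>2\ep$. Since $\ep$ is arbitrary, $\|\p_t\phi\|=0$.

Finally, average in time the virial identity
\[
\frac d{dt}\int\p_t\phi\cdot(x\cdot\nabla\phi)\,dx=\frac{d-2}2\int|\nabla\phi|^2dx-\frac d2\int|\p_t\phi|^2dx .
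\]
The integral on the left is bounded by \eqref{final}, so $\|\nabla\phi\|=0$ as well. The conserved energy is therefore zero, and $\phi$ is constant. This contradiction proves Proposition~\ref{p:rig}, and with it Theorem~\ref{t:main}. \qed

\end{document}
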